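\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\cores}{\operatorname{cor}}

\begin{document}

\title{Two descent theorems and the norm principle for Galois extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a semi-simple group of any type over an infinite field $k$. Let $L/k$ be a finite Galois extension with group $\Gamma$, of degree prime to a small explicit set of primes attached to $G$. We prove that
$$G(k)/R=(G(L)/R)^{\Gamma},$$
and that a descent datum on a principal $G$-bundle over $L$ is effective as soon as it is given modulo $R$-equivalence. {\it Both theorems hold in every characteristic and include the anisotropic groups of type $E_8$.} They imply the norm principle for all reductive groups and all Galois extensions of degree prime to $6$.
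\end{abstract}

\section{Main results}

In this paper $k$ is an infinite field, reductive groups are connected, and principal bundles are called torsors. For a field $K$ write $O_K$ for the semi-local ring of $\Aff^1_K$ at the points $0$ and $1$. For a reductive $K$-group $H$ put
$$RH(K)=\{h(1)\ :\ h\in H(O_K),\ h(0)=1\}.$$
This is the normal subgroup of $R$-trivial elements of $H(K)$. If $X$ is an $H$-torsor, its set of $R$-equivalence classes is $X(K)/R=X(K)/RH(K)$.

For a semi-simple $k$-group $G$ let $S(G)$ consist of the following primes:
\begin{itemize}
\item the prime $2$ and the primes dividing the order of the center of $G^{sc}$;
\item the prime $3$, if $G$ has a factor of type $G_2$, $F_4$, $E_6$, $E_7$, $E_8$ or trialitarian $D_4$;
\item the prime $5$, if $G$ has a factor of type $E_8$.
\end{itemize}
This is essentially the set introduced in \cite[\S2.2]{Se}. We always include $2$, and we include $3$ for $G_2$.

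\begin{thm}[Theorem A]\label{ThmA}
Let $G$ be a semi-simple $k$-group. Let $L/k$ be a finite Galois extension with group $\Gamma$, of degree prime to $S(G)$. Then for every $G$-torsor $X$ over $k$ the map
$$X(k)/R\to (X(L)/R)^{\Gamma}$$
is bijective. In particular $G(k)/R=(G(L)/R)^{\Gamma}$.
\end{thm}

Let $E$ be a $G$-torsor over $L$ which is isomorphic to each of its $\Gamma$-conjugates, and let $H=\Aut(E)$. The group $\mathfrak A(E)$ of semilinear automorphisms of $E$ is an extension
$$1\to H(L)\to \mathfrak A(E)\to\Gamma\to 1 .$$
A splitting of it is a descent datum on $E$.

\begin{thm}[Theorem B]\label{ThmB}
Let $G$, $L$ and $\Gamma$ be as in Theorem \ref{ThmA}, and let $E$ be as above.
\begin{itemize}
\item[\rm(a)] Every splitting of $\mathfrak A(E)/RH(L)\to\Gamma$ lifts to a descent datum on $E$.
\item[\rm(b)] If $\Gamma$ is cyclic, or if $G$ has no factor of type $E_8$, then $E$ comes from a $G$-torsor over $k$.
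\end{itemize}
\end{thm}

Panin \cite{Pa1} proves purity for the functor $\mathcal F(A)=C(A)/\mu(G(A))$, where $\mu$ is a morphism from a reductive group to a torus. He names as the main difficulty that $\mathcal F$ is not known to have transfers, because the norm principle is not known for $\mu$. Theorem \ref{ThmA} gives the following.

\begin{thm}\label{ThmC}
Let $\mathcal O$ be a regular semi-local domain containing a field. Let $\mu:G\to C$ be a smooth morphism from a reductive $\mathcal O$-group scheme to an $\mathcal O$-torus, with reductive kernel. If $\mathcal O'/\mathcal O$ is a finite \'etale Galois extension of degree prime to $6$, then
$$N_{\mathcal O'/\mathcal O}\big(\mu(G(\mathcal O'))\big)\subset\mu(G(\mathcal O)).$$
If $\mathcal O$ is a field, this holds for every homomorphism $\mu:G\to C$.
\end{thm}

\begin{rem}
The norm principle for arbitrary separable extensions is not settled here. Our method needs both the Galois hypothesis and the condition on the degree. In Theorem \ref{ThmB}(b) we do not know whether the hypothesis on $\Gamma$ can be dropped in type $E_8$.
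\end{rem}

For tori, and for simply connected or adjoint groups of classical type, the group $G(k)/R$ has explicit descriptions which provide norm maps; see \cite{CTS}, \cite{Me2}, \cite{CM}, \cite{Gi3}. In those cases the equality $G(k)/R=(G(L)/R)^\Gamma$ follows by restriction and corestriction. No such description is available for general anisotropic exceptional groups, where $G(k)/R$ is not even known to be commutative. The model for Theorem \ref{ThmB} is the theorem of Rosenberg and Ware \cite{RW} on quadratic forms over Galois extensions of odd degree. For hermitian forms in extensions of odd degree see \cite{BL}.

The norm principle is known for $R$-trivial elements (Gille \cite{Gi1}, Merkurjev \cite{Me1}), for groups without factors of types $D_n$, $E_6$, $E_7$ (Barquero and Merkurjev \cite{BM}), and for the factors of type $D_n$ which come from quadratic forms in characteristic not $2$ (Scavia \cite{Sc}).

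{\it The plan of the proof is as follows.} One may assume that $\Gamma$ has prime order $\ell$. If $\gamma$ is a general semilinear automorphism of a torsor, then $\gamma^\ell$ lies in a unique maximal torus, and this torus descends to $k$. Inside this torus we correct $\gamma$ to a descent datum. As $\gamma$ moves in a rational family, the descended torsor turns out to be unramified, and hence constant. This gives the surjectivity in Theorem \ref{ThmA}. The injectivity comes from the monodromy of these families along loops. The Grothendieck--Serre theorem is used to pass from generic points to semi-local rings.

The passage from $\gamma$ to $\gamma^\ell$ is the norm map of the theory of base change \cite{Ko}; for quadratic extensions the corresponding torus is used in \cite{Sc}. The use of the Raghunathan--Ramanathan theorem to make a family of torsors constant goes back to Serre and Gille, see \cite{Gi1}.

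Section \ref{SecTori} collects facts on tori. Section \ref{SecDatum} constructs the descent data, Section \ref{SecUnr} shows that they are unramified, and Section \ref{SecHom} shows that they are constant in families. Section \ref{SecLoops} treats loops. Theorems \ref{ThmA} and \ref{ThmB} are proved in Section \ref{SecAB}, and Theorem \ref{ThmC} in Section \ref{SecC}.

\section{Maximal tori and $R$-equivalence}\label{SecTori}

We use two known theorems.

\begin{thm}[\cite{FP}, \cite{Pa2}]\label{GS}
Over a regular semi-local domain containing a field, a generically trivial torsor under a reductive group scheme is trivial.
\end{thm}

\begin{thm}[\cite{RR}, \cite{Gi2}]\label{RR}
Let $H$ be a reductive group over a field $K$. An $H$-torsor over $\Aff^1_K$ which is trivial over $\Aff^1_{K^{sep}}$ is the pull-back of a torsor over $K$.
\end{thm}

Reductive groups are unirational. So $RH(K)$ is Zariski dense in $H$ if $K$ is infinite. Applied to a Weil restriction, this shows that $RH(L)$ is dense in $R_{L/k}H$ for a reductive $L$-group $H$.

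A section $h$ of a reductive group scheme is called {\it regular} if in every geometric fibre the eigenvalue $1$ of $\operatorname{Ad}(h)$ has multiplicity equal to the rank. A regular section lies in a unique maximal torus, namely the identity component of its centralizer \cite[Exp.~XIII]{SGA3}.

Until Section \ref{SecC} the group $G$ is semi-simple over $k$. Let $z$ be the order of the center of $G^{sc}$. Fix a maximal $k$-torus $T_0\subset G$, with normalizer $N$ and Weyl group $W=N/T_0$. For a $W$-torsor $\Omega$ over a $k$-algebra $A$, let $T_\Omega$ be the twist of $T_0$ by $\Omega$. If $E$ is a $G$-torsor over $A$, the maximal tori of $\Aut(E)$ correspond to the reductions $P\subset E$ to $N$. The torus corresponding to $P$ is $T_\Omega$ with $\Omega=P/T_0$.

\begin{lem}\label{exponent}
There is an integer $e>0$, with all prime factors in $S(G)$, such that the $e$-th power map of $T_\Omega$ factors as
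$$T_\Omega\xrightarrow{\ i\ }R_{B/A}\mathbb G_m\xrightarrow{\ j\ }T_\Omega .$$
Here $B$ is a finite \'etale $A$-algebra, and $B$, $i$, $j$ are functorial in $(A,\Omega)$.
\end{lem}

\begin{proof}
For each irreducible component of the root system take the family of weights $\omega$ in the table below. Let $\omega^\vee$ be the matching coweight, namely $\pm e_i$, the coroot, or the corresponding minuscule coweight.
$$
\begin{array}{l|l|c}
\text{type}&\text{family}&c\\ \hline
A_n,B_n,C_n,\ \text{non-trialitarian }D_n&\pm e_i&2\\
G_2&\text{long roots}&6\\
F_4,\ \text{trialitarian }D_4&\text{long roots}&12\\
E_6,\ E_7&\text{the }54\text{, resp. }56\text{, minuscule weights}&12\\
E_8&\text{roots}&60
\end{array}
$$
The endomorphism $x\mapsto\sum_\omega\langle\omega,x\rangle\omega^\vee$ commutes with the Weyl group, so it is a scalar on this component. Taking the trace shows that the scalar is $c$.

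The families can be chosen so that their union is stable under the Galois group. The elements $z\omega$ are characters of $T_0$, and the elements $z\omega^\vee$ are cocharacters. Put $e=z^2\cdot\operatorname{lcm}(c)$. Then multiplication by $e$ on $X_*(T_0)$ factors through the permutation module on the union of the families, compatibly with $W$ and the Galois group. Now twist by $\Omega$.
\end{proof}

\begin{cor}\label{killed}
If $A$ is semi-local, then $H^1(A,T_\Omega)$ is killed by $e$. If $K\supset k$ is a field and $H$ is the automorphism group of a $G$-torsor over $K$, then $H(K)/R$ has exponent dividing $e$.
\end{cor}

\begin{proof}
The first assertion holds because $\operatorname{Pic}(B)=0$. For the second, every class in $H(K)/R$ contains a regular element $h$. The element $h^e$ is the image of a point of the rational torus $R_{B/K}\mathbb G_m$.
\end{proof}

\begin{lem}\label{gerbe}
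The obstruction $o(\Omega)\in H^2(A,T_\Omega)$ to lifting $\Omega$ to an $N$-torsor is killed by $2z$.
\end{lem}

\begin{proof}
The $z$-th power map of $T_\Omega$ factors through its image in the adjoint group. So it is enough to show that $2\,o(\Omega)=0$ when $G$ is adjoint.

The pair $(G,T_0)$ is a twisted form of a split pair $(G_s,T_s)$. The group $\mathcal N=\Aut(G_s,T_s)$ is an extension of the automorphism group $\mathcal W$ of the root system by $T_s$. Twisting identifies $o(\Omega)$ with the obstruction to lifting a certain $\mathcal W$-torsor to $\mathcal N$. By Tits \cite{Ti}, the standard lifts of the simple reflections and the pinned automorphisms generate a subgroup of $\mathcal N(k)$ which maps onto $\mathcal W$ with kernel killed by $2$. Hence the push-out of $\mathcal N$ along the squaring map of $T_s$ is a split extension, and $2\,o(\Omega)=0$.
\end{proof}

\section{Descent data attached to regular automorphisms}\label{SecDatum}

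{\it In Sections \ref{SecDatum}--\ref{SecLoops} the group $\Gamma=\langle\sigma\rangle$ has prime order $\ell\notin S(G)$.} Fix an integer $m$ with
$$m\equiv0\pmod e,\qquad m\equiv1\pmod\ell .$$
For a $k$-algebra $A$ write $A'=A\otimes_kL$.

Let $E$ be a $G$-torsor over $L$ and $H=\Aut(E)$. Let $\Sigma(A)$ be the set of $\sigma$-semilinear automorphisms of $E_{A'}$. The functor $\Sigma$ is a torsor under $R_{L/k}H$. For $\gamma\in\Sigma(A)$ and $h\in H(A')$ put $\gamma(h)=\gamma h\gamma^{-1}$. A descent datum is an element $\delta\in\Sigma(A)$ with $\delta^\ell=1$. It defines a $G$-torsor $E^\delta$ over $A$. Two descent data define isomorphic torsors if and only if they are conjugate under $H(A')$.

\begin{defn}
An element $\gamma\in\Sigma(A)$ is {\it regular} if $\gamma^\ell\in H(A')$ is regular. In that case $T'_\gamma\subset H_{A'}$ denotes the maximal torus containing $\gamma^\ell$. A {\it corrector} of $\gamma$ is an element $t\in T'_\gamma(A')$ such that
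$$t\cdot\gamma(t)\cdots\gamma^{\ell-1}(t)=\gamma^\ell .$$
\end{defn}

\begin{prop}\label{corrector}
Let $A$ be semi-local and let $\gamma\in\Sigma(A)$ be regular. Then $\gamma$ has a corrector $t$. Every other corrector has the form $t\,s\,\gamma(s)^{-1}$ with $s\in T'_\gamma(A')$.
\end{prop}

\begin{proof}
Let $P\subset E_{A'}$ be the $N$-torsor corresponding to $T'_\gamma$. It is stable under $\gamma$, and $\gamma^\ell$ acts trivially on $P/T_0$. So $\gamma$ descends $P/T_0$ to a $W$-torsor $\Omega$ over $A$. Conjugation by $\gamma$ descends $T'_\gamma$ to $T=T_\Omega$.

The class $o(\Omega)$ vanishes over $A'$, so it is killed by $\ell$. By Lemma \ref{gerbe} it is zero. Choose a lift $P_0$ of $\Omega$ over $A$. Then $P$ differs from $P_{0,A'}$ by a class $\eta\in H^1(A',T)$. This class is $\Gamma$-invariant, because of $\gamma$, and it is killed by $e$. The restriction of $\cores(\eta)$ is $\ell\eta$. Hence $\eta$ comes from $H^1(A,T)$, and $P$ descends to a lift of $\Omega$ over $A$.

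The resulting descent datum on $P$ acts on $P/T_0$ in the same way as $\gamma$. So it equals $t^{-1}\gamma$ with $t\in T(A')$. The relation $(t^{-1}\gamma)^\ell=1$ says that $t$ is a corrector.

Two correctors differ by an element of norm one. The group $H^1(\Gamma,T(A'))$ embeds in $H^1(A,T)$, so it is killed by both $\ell$ and $e$. It is therefore zero, which gives the second assertion.
\end{proof}

For a regular $\gamma$ with a corrector $t$ set
\begin{equation}\label{delta}
\delta(\gamma,t)=t^{-m}\gamma^m\in T'_\gamma(A')\,\gamma .
\end{equation}
Since $\gamma^m$ acts on $T'_\gamma$ as $\gamma$ does, we have $\delta(\gamma,t)^\ell=\gamma^{-\ell m}\gamma^{\ell m}=1$. So $\delta(\gamma,t)$ is a descent datum. The construction commutes with base change and with conjugation by $H(A')$. It has the following properties.
\begin{itemize}
\item[(i)] One has $\delta(\gamma,\,ts\gamma(s)^{-1})=s^{-m}\,\delta(\gamma,t)\,s^m$.
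\item[(ii)] Let $\gamma=h\delta$, where $\delta$ is a descent datum, $h\in H(A')$ commutes with $\delta$, and $h^\ell$ is regular. Then $h$ is a corrector of $\gamma$ and $\delta(\gamma,h)=\delta$.
\item[(iii)] If $A=k$, the elements $t^m$ and $s^m$ are $R$-trivial. Hence $\delta(\gamma,t)$ lies in $RH(L)\gamma^m$, and its $RH(L)$-conjugacy class depends only on $\gamma$.
\end{itemize}

\section{Unramified torsors}\label{SecUnr}

Let $r$ be the rank of $G$. Let $H^{(1)}\subset H$ be the open set where the eigenvalue $1$ of $\operatorname{Ad}$ has multiplicity at most $r+2$. Its complement has codimension at least $2$. Indeed, over an algebraic closure take a Borel subgroup $B$ with unipotent radical $U$. Let $B_2\subset B$ be the preimage of the locus in $B/U$ where two distinct positive roots take the value $1$. Then $B_2$ has codimension at least $2$ in $B$, and $H\setminus H^{(1)}$ is the image of $H\times^BB_2$.

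Let $\Sigma^{(1)}\subset\Sigma$ be the open set of those $\gamma$ for which $\gamma^\ell$ lies in $H^{(1)}$. Over $k^{sep}$ the variety $\Sigma$ is a product of $\ell$ copies of $H$, and each component of $\gamma\mapsto\gamma^\ell$ is a product map. So {\it the complement of $\Sigma^{(1)}$ also has codimension at least $2$.}

\begin{lem}\label{rankone}
Let $K\supset k$ be a field such that $K'$ is a field. Let $M$ be a reductive subgroup of rank $r$ and of semi-simple rank one in the automorphism group of a $G$-torsor over $K$. Then the map $H^1(K,M)\to H^1(K',M)$ has trivial kernel.
\end{lem}

\begin{proof}
We use flat cohomology. Let $Z$ be the center of $M$, so that $M/Z=\mathrm{PGL}_1(Q)$ for a quaternion algebra $Q$. Let $T\subset M$ be a maximal torus and $w$ its Weyl reflection. The homomorphism $T\to Z$, $t\mapsto t\,w(t)$, is the squaring map on $Z$. By Corollary \ref{killed} the group $H^1(K,Z)$ is therefore killed by $2e$.

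Let $\xi$ be in the kernel. Its image in $H^1(K,M/Z)$ is a quaternion algebra which becomes isomorphic to $Q$ over an extension of odd degree. So this image is trivial, and $\xi$ comes from some $\zeta\in H^1(K,Z)$.

Consider the map $\mathrm{SL}_1(Q)\to M$. It shows that the boundary map $\partial:(M/Z)(K)\to H^1(K,Z)$ is the reduced norm $Q^\times/K^\times\to H^1(K,\mu_2)$ followed by the map induced by $\mu_2\to Z$. The same holds over $K'$. Thus $\zeta_{K'}$ is the image of some $\lambda\in\Nrd(Q_{K'}^\times)$. Then $\ell\zeta$ is the image of $N_{K'/K}(\lambda)$, which lies in $\Nrd(Q^\times)$. So $\ell\zeta$ lies in the image of $\partial$. Since $\ell$ is prime to $2e$, so does $\zeta$. Hence $\xi$ is trivial.
\end{proof}

\begin{prop}\label{unramified}
Let $A\supset k$ be a complete discrete valuation ring with fraction field $K$ and residue field $\kappa$. Suppose that $\kappa'$ is a field. Let $\gamma\in\Sigma^{(1)}(A)$ be regular over $K$, and let $t$ be a corrector of $\gamma_K$. Then the torsor $E^{\delta(\gamma_K,t)}$ extends to $A$.
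\end{prop}

\begin{proof}
Put $g=\gamma^\ell\in H(A')$, and let $T'\subset H_{K'}$ be the maximal torus containing $g$. For each root $\alpha$ of $T'$ the value $\alpha(g)$ is a unit, being an eigenvalue of $\operatorname{Ad}(g)$. If no $\alpha(g)$ is congruent to $1$, then $\gamma$ is regular over $A$. In that case we conclude by Proposition \ref{corrector} and property (i).

Otherwise there is exactly one pair of roots $\pm\alpha$ with $\alpha(g)\equiv1$. This pair is stable under the Galois group of $K'$ and under $\gamma$. Let $Z'\subset T'$ be the subtorus of codimension one killed by $\alpha$.

\begin{clm}
The schematic closure of $Z'$ in $H_{A'}$ is a torus.
\end{clm}

This may be checked over the valuation ring $A_1$ of a finite extension $K_1/K'$ which splits $T'$. A Borel subgroup containing $T'_{K_1}$ extends to a Borel subgroup $B=T_1\ltimes U$ over $A_1$, with $T_1$ a split torus. Write $g=t_1u$ in $B(A_1)$ and take $\alpha$ positive.

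For every other positive root $\beta$ the element $1-\beta(t_1)$ is a unit. Conjugating by elements of the root subgroups $U_\beta(A_1)$, in order of increasing height, we may therefore assume that $u\in U_\alpha(A_1)$. Let $Z_1\subset T_1$ be the subtorus of codimension one killed by $\alpha$. It centralizes $g$, so its generic fibre lies in $T'_{K_1}$. It has the same image in $B/U$ as $Z'$, so its generic fibre is $Z'_{K_1}$. This proves the Claim.

Let $M'\subset H_{A'}$ be the centralizer of this torus. It is a reductive $A'$-group scheme of semi-simple rank one. It is normalized by $\gamma$ and contains $g$, and its generic fibre contains $T'$.

Over an algebraic closure of $\kappa$, the map $h\mapsto(h\gamma)^\ell$ on $R_{\kappa'/\kappa}M'_{\kappa'}$ has components of the form $(h_1,\dots,h_\ell)\mapsto h_1\cdots h_\ell\, g$. So $h\gamma$ is regular for $h$ in a dense open set. The field $\kappa$ is infinite and $M'$ is smooth. Hence there is $h\in M'(A')$ such that $\gamma_1=h\gamma$ is regular over $A$.

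The closure of $Z'$ centralizes $\gamma_1^\ell$, so it lies in $T'_{\gamma_1}$. Therefore $T'_{\gamma_1}\subset M'$. Choose a corrector of $\gamma_1$ over $A$, and let $\delta_1$ be the corresponding descent datum. By (\ref{delta}), both $\delta_1$ and $\delta(\gamma_K,t)$ lie in $M'(K')\gamma$. So they differ by a cocycle of $\Gamma$ with values in $M(K')$, where $M$ is the group obtained from $M'$ by descent along $\delta_1$. This cocycle is a coboundary by Lemma \ref{rankone}. Thus $E^{\delta(\gamma_K,t)}$ is the generic fibre of $E^{\delta_1}$.
\end{proof}

\section{A homotopy invariance theorem}\label{SecHom}

\begin{thm}\label{homotopy}
Let $\gamma_0,\gamma_1\in\Sigma(k)$ be regular, with correctors $t_0,t_1$. Suppose that $\gamma_1\gamma_0^{-1}\in RH(L)$. Then $\delta(\gamma_0,t_0)$ and $\delta(\gamma_1,t_1)$ are conjugate under $RH(L)$.
\end{thm}

\begin{proof}
Choose $u\in H(O_L)$ with $u(0)=1$ and $u(1)=\gamma_1\gamma_0^{-1}$. By unirationality and generic flatness there is a flat morphism $\psi_0$ from a non-empty open subset of some $\Aff^n_L$ to $H$. After a translation in $H$ we may assume that $\psi_0(a_0)=1$ for an $L$-point $a_0$. The formula $\psi(x,a)=\psi_0(a)u(x)$ defines a flat morphism $\psi:V'\to H$ on an open set $V'\subset\Aff^{n+1}_L$ which contains $q_0=(0,a_0)$ and $q_1=(1,a_0)$.

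Put $\mathbf V=R_{L/k}\Aff^{n+1}_L$ and $V=R_{L/k}V'$. Then $\mathbf V$ is an affine space over $k$, and $q_0,q_1$ are $k$-points of its open subset $V$. We get a flat morphism
$$\gamma=R_{L/k}(\psi)\cdot\gamma_0:V\to\Sigma,\qquad \gamma(q_0)=\gamma_0,\quad\gamma(q_1)=\gamma_1 .$$
Let $A$ be the semi-local ring of $\mathbf V$ at $q_0,q_1$, and let $K=k(\mathbf V)$. The element $\gamma$ is regular over $A$. Choose a corrector $t$ over $A$, and put $\delta=\delta(\gamma,t)$ and $\mathcal E=E^\delta$.

\begin{clm}
The torsor $\mathcal E_K$ extends to the local ring of each point $\eta\in\mathbf V$ of codimension one.
\end{clm}

By formal gluing it is enough to prove this over the completed local ring. Suppose first that $L$ embeds in $k(\eta)$. Then $L$ embeds in the completed local ring, and over its fraction field $\mathcal E$ is a pull-back of $E$. So it extends.

This covers every $\eta\notin V$. Indeed, over $k^{sep}$ the space $\mathbf V$ is a product of affine spaces indexed by the embeddings of $L$. Each irreducible divisor in the complement of $V$ is pulled back from exactly one factor. So its stabilizer in the Galois group fixes $L$.

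In the remaining case $\eta\in V$ and $k(\eta)\otimes_kL$ is a field. Since $\gamma$ is flat, it maps $\eta$ into $\Sigma^{(1)}$. Proposition \ref{unramified} applies, and the Claim follows.

Spreading out and gluing, we extend $\mathcal E$ to an open set $U\subset\mathbf V$ which contains $q_0,q_1$ and whose complement has codimension at least $2$. Consider the affine line over $K$ through $q_0$ and the generic point of $\mathbf V$. It lies in $U_K$.

Over $K^{sep}$ the restriction of $\mathcal E$ to this line is generically trivial, because $\mathcal E_{A'}=E_{A'}$. A generically trivial torsor under a split group on the affine line reduces to a Borel subgroup, and so it is trivial. Theorem \ref{RR} now gives $\mathcal E_K\cong\mathcal E(q_0)_K$. Theorem \ref{GS}, applied to the torsor of isomorphisms, gives $\mathcal E\cong\mathcal E(q_0)_A$.

Thus $\delta=w^{-1}\delta(q_0)w$ for some $w\in H(A')$. The element $w(q_0)$ commutes with $\delta(q_0)$. Hence $w(q_0)^{-1}w(q_1)$ conjugates $\delta(q_0)$ into $\delta(q_1)$. Restricting $w$ to the line through $q_0$ and $q_1$ shows that this element is $R$-trivial. It remains to apply property (iii).
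\end{proof}

\begin{cor}\label{rigid}
Let $\delta_0,\delta_1\in\Sigma(k)$ be descent data with $\delta_1\delta_0^{-1}\in RH(L)$. Then they are conjugate under $RH(L)$.
\end{cor}

\begin{proof}
Choose an $R$-trivial $k$-point $h_i$ of $\Aut(E^{\delta_i})$ such that $h_i^\ell$ is regular. Apply Theorem \ref{homotopy} to $\gamma_i=h_i\delta_i$ and use property (ii).
\end{proof}

\section{Loops and their monodromy}\label{SecLoops}

\begin{thm}\label{faithful}
One has $G(k)\cap RG(L)=RG(k)$.
\end{thm}

Take $g\in G(k)\cap RG(L)$. Multiplying $g$ by an element of $RG(k)$, we may assume that $g^\ell$ is regular. Let $T\subset G$ be the maximal $k$-torus containing $g$. In this section $E$ is the trivial torsor, so that $\Sigma(A)=G(A')\sigma$. Put $\gamma_0=g\sigma$. It is regular, $g$ is a corrector of it, and $\delta(\gamma_0,g)=\sigma$.

Write $O=O_k$, with coordinate $x$. Let $D$ be the semi-local ring of the $(x,y)$-plane over $k$ at the four points of $\{0,1\}^2$. Note that $O'=O_L$.

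\begin{defn}
A {\it loop} is an element $a\in G(O')$ with $a(0)=a(1)=1$. It is {\it null} if there is $h\in G(D')$ with
$$h(0,y)=h(1,y)=h(x,0)=1,\qquad h(x,1)=a(x).$$
The null loops form a normal subgroup of the group of loops. The quotient is denoted by $\pi$.
\end{defn}

\begin{lem}\label{pi}
The group $\pi$ is commutative and is killed by $e$. Conjugation by $RG(L)$ acts trivially on it.
\end{lem}

\begin{proof}
Let $a$ and $b$ be loops. The element $[a(x),b(xy)]$ shows that $[a,b]$ is null. Let $u\in G(O')$ satisfy $u(0)=1$. The element $[a(x),u(y)]$ shows that $u(1)$ acts trivially on $\pi$.

The section $ga\in G(O')$ is regular. So it lies in a maximal torus of $G_{O'}$, and both closed fibres of this torus are $T_L$. With $i$ and $j$ as in Lemma \ref{exponent}, put
$$f(x,y)=j\big(1-y+y\cdot i(ga(x))\big)\in G(D').$$
The argument of $j$ is a unit, since it is a unit at the closed points. By functoriality $f(0,y)=f(1,y)$. Therefore $f(0,y)^{-1}f(x,y)$ shows that the loop $g^{-e}(ga)^e$ is null. As $g$ acts trivially on $\pi$, the class of this loop is that of $a^e$.
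\end{proof}

\begin{defn}
A {\it frame} of a regular element $\gamma\in\Sigma(A)$ is a pair $(t,w)$, where $t$ is a corrector of $\gamma$ and $w\in G(A')$ satisfies $w\,\delta(\gamma,t)\,w^{-1}=\sigma$.
\end{defn}

\begin{lem}\label{frames}
Let $A$ be $O$ or $D$. If $\gamma\in\Sigma(A)$ takes the value $\gamma_0$ at all closed points, then $\gamma$ has a frame.
\end{lem}

\begin{proof}
Choose a corrector $t$, and let $K$ be the fraction field of $A$. Restrict $\gamma$ to the line over $K$ joining the origin to the generic point. This shows that $\gamma_K\gamma_0^{-1}\in RG(K')$. By Theorem \ref{homotopy}, applied to $K'/K$, the torsor $E^{\delta(\gamma,t)}$ is trivial over $K$. By Theorem \ref{GS} it is trivial over $A$.
\end{proof}

Let $(t,w)$ be a frame of the constant element $\gamma_0$ over $A$, where $A$ is $k$ or $O$. By Proposition \ref{corrector} we have $t=g\,s\,\sigma(s)^{-1}$ with $s\in T(A')$. By property (i) the element $ws^{-m}$ commutes with $\sigma$, so it lies in $G(A)$. For $A=k$ define
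$$\nu(t,w)=\text{the class of }ws^{-m}\text{ in }G(k)/R .$$
The element $s$ is unique up to $T(k)$, and $T(k)^m\subset RG(k)$. So $\nu$ is well defined. The case $A=O$ of the same construction gives the following fact.
\begin{itemize}
\item[$(*)$] The two closed fibres of a frame of $\gamma_0$ over $O$ have the same invariant $\nu$.
\end{itemize}

For a loop $c$ choose a frame $(t,w)$ of $c\gamma_0\in\Sigma(O)$. Define the {\it monodromy} of $c$ by
$$\operatorname{mon}(c)=\nu\big(t(0),w(0)\big)^{-1}\,\nu\big(t(1),w(1)\big)\in G(k)/R .$$

\begin{lem}\label{monodromy}
The monodromy does not depend on the frame, and it depends only on the class of $c$ in $\pi$.
\end{lem}

\begin{proof}
Put $\gamma=c\gamma_0$. By Proposition \ref{corrector} and property (i), any other frame has the form
$$(t\,s\,\gamma(s)^{-1},\ bws^m),\qquad s\in T'_\gamma(O'),\quad b\in G(O).$$
Passing to it multiplies the two values of $\nu$ on the left by $b(0)$ and $b(1)$. These have the same class in $G(k)/R$, so the monodromy is unchanged.

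Now let $h\in G(D')$ be as in the definition of a null loop. By Lemma \ref{frames} the element $h(x,y)c(x)\gamma_0\in\Sigma(D)$ has a frame. Its restrictions to $y=0$ and $y=1$ compute the monodromy of $c$ and of $h(x,1)c$. Its restrictions to $x=0$ and $x=1$ are frames of $\gamma_0$. The two monodromies agree by $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{faithful}]
Let $\tau$ be conjugation by $\gamma_0$. Let $v\in G(O')$ satisfy $v(0)=1$ and $v(1)\in\{1,g\}$. Then $c_v=v^{-1}\tau(v)$ is a loop, and $c_v\gamma_0=v^{-1}\gamma_0v$ has the frame $(v^{-1}gv,\,v)$. At both closed points the corrector is $g$. Hence
\begin{equation}\label{monv}
\operatorname{mon}(c_v)=\text{the class of }v(1)\text{ in }G(k)/R .
\end{equation}

Since $g\in RG(L)$, we can choose $v$ with $v(1)=g$. By Lemma \ref{pi} the automorphism $\tau^\ell$ acts trivially on $\pi$. We have
$$c_v\,\tau(c_v)\cdots\tau^{\ell-1}(c_v)=v^{-1}g^\ell\,v\,g^{-\ell}.$$
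This loop is null, as one sees from
$$h(x,y)=v(x)^{-1}\,v(x+y-xy)^{\ell}\,v(x)\,v(x+y-xy)^{-\ell}.$$
So $c_v$ defines a cocycle of $\mathbb Z/\ell$ with values in $\pi$. The group $\pi$ is commutative and killed by $e$, so this cocycle is a coboundary. That is, $c_v=c_a$ in $\pi$ for some loop $a$. By Lemma \ref{monodromy} and (\ref{monv}), the class of $g$ in $G(k)/R$ equals the class of $a(1)=1$.
\end{proof}

\section{Proof of Theorems \ref{ThmA} and \ref{ThmB}}\label{SecAB}

Now $\Gamma$ is any finite group of order prime to $S(G)$. Its order is odd, so it is solvable \cite{FT}. We argue by induction on $|\Gamma|$. Let $\Gamma_1\subset\Gamma$ be a normal subgroup of prime index $\ell$, and let $k_1=L^{\Gamma_1}$.

\begin{proof}[Proof of Theorem \ref{ThmA}]
By induction $X(k_1)/R=(X(L)/R)^{\Gamma_1}$, compatibly with $\Gamma/\Gamma_1$. So we may assume that $\Gamma=\langle\sigma\rangle$ has prime order. The injectivity is then Theorem \ref{faithful}.

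Let $p\in X(L)$ have an invariant class. Then $\sigma(p)=pu$ with $u\in RG(L)$, and $u\sigma$ is a descent datum on the trivial torsor. By Corollary \ref{rigid} we have $u\sigma=b\sigma b^{-1}$ with $b\in RG(L)$. Thus $u=b\,\sigma(b)^{-1}$ and $\sigma(pb)=pb$. So $pb$ is a $k$-point in the class of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}(a)]
Suppose first that $\Gamma=\langle\sigma\rangle$ has prime order $\ell$. The splitting is given by a class $RH(L)\gamma\subset\Sigma(k)$ with $\gamma^\ell\in RH(L)$. By density we may take $\gamma$ regular. Choose a corrector $t$. By property (iii) the descent datum $\delta(\gamma,t)$ lies in $RH(L)\gamma^m=RH(L)\gamma$.

In general let $\theta$ be the given splitting. By induction $\theta|_{\Gamma_1}$ lifts to a descent datum $\delta:\Gamma_1\to\mathfrak A(E)$. This gives a torsor $E_1$ over $k_1$. Put $H_1=\Aut(E_1)$, and let $\sigma\in\Gamma$ generate $\Gamma/\Gamma_1$.

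The $\sigma$-semilinear automorphisms $\gamma$ of $E$ are the $L$-points of the $H_1$-torsor $\operatorname{Isom}(\sigma^*E_1,E_1)$. An element $\rho\in\Gamma_1$ acts on them by
$$\gamma\mapsto\delta(\rho)\,\gamma\,\delta(\sigma^{-1}\rho\sigma)^{-1}.$$
The class $\theta(\sigma)$ is invariant, because $\theta$ is a homomorphism. By Theorem \ref{ThmA} it contains an invariant element $\gamma$. This element normalizes $\delta(\Gamma_1)$ and induces a semilinear automorphism of $E_1$.

Write $\gamma^\ell=h\,\delta(\sigma^\ell)$. Then $h$ lies in $H_1(k_1)\cap RH(L)$, which equals $RH_1(k_1)$ by Theorem \ref{ThmA}. Apply the case of prime order to $E_1$ and $k_1/k$. It allows us to multiply $\gamma$ by an element of $RH_1(k_1)$ so that $h=1$. Then $\gamma$ and $\delta(\Gamma_1)$ generate a subgroup of $\mathfrak A(E)$ which maps isomorphically onto $\Gamma$ and lifts $\theta$.
\end{proof}

\begin{lem}\label{locfin}
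Let $H$ be a semi-simple group without factors of type $E_8$ over an infinite field $K$. Then the group $H(K)/R$ is locally finite.
\end{lem}

\begin{proof}
The groups $H(K)/R$ and $H^{ad}(K)/R$ are torsion by Corollary \ref{killed}. The kernel of $H(K)/R\to H^{ad}(K)/R$ is central, because $RH^{ad}(K)$ acts trivially on $H(K)/R$. The cokernel of $H^{sc}(K)\to H^{ad}(K)$ is commutative. So it suffices to treat the image of $H^{sc}(K)$ in $H^{ad}(K)/R$.

The families in Lemma \ref{exponent} consist of pairs $\pm\omega$. Summing over the pairs gives the scalar $c/2$, which divides $6$. Hence, for a maximal torus $T^{sc}\subset H^{sc}$, the map $T^{sc}\to T^{ad}$, $t\mapsto t^6$, factors through a torus whose cocharacter lattice has a basis permuted up to sign by the Galois group. Such a torus is a product of Weil restrictions of one-dimensional tori, so it is rational. The image in question therefore has exponent dividing $6$. It is locally finite by a theorem of M.~Hall \cite{Ha}.
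\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}(b)]
By (a) it is enough to split the map $\mathfrak A(E)/RH(L)\to\Gamma$. Its kernel $H(L)/R$ has exponent dividing $e$, which is prime to $|\Gamma|$. If $\Gamma$ is cyclic, the $e$-th power of a lift of a generator generates a complement to the kernel. If $G$ has no factor of type $E_8$, choose lifts of all elements of $\Gamma$. They generate a finite group by Lemma \ref{locfin}, and the Schur--Zassenhaus theorem applies.
\end{proof}

\section{Proof of Theorem \ref{ThmC}}\label{SecC}

\begin{proof}[The case of a field]
Write $k=\mathcal O$. The algebra $\mathcal O'$ is a product of Galois extensions of degree prime to $6$. So we may assume that it is a field $L$, with group $\Gamma$. Let $G^{sc}$ be the simply connected cover of the derived group of $G$, and let $Z$ be its center. For a field $K\supset k$ put
$$\mathcal B(K)=\ker\big[H^1(K,Z)\to H^1(K,G^{sc})\big].$$
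This is the image of $G^{ad}(K)$ under the boundary map, so it is a subgroup.

\begin{clm}
The corestriction maps $\mathcal B(L)$ into $\mathcal B(k)$.
\end{clm}

For finite $k$ this follows from Lang's theorem. Let $k$ be infinite. We may treat the $k$-simple factors of $G^{sc}$ separately. In type $E_8$ the center is trivial.

In type $A$, embed $Z$ in a quasi-trivial torus $P$. Then $\mathcal B(K)$ is the image of $((G^{sc}\times P)/Z)(K)$ under the map to $(P/Z)(K)$ followed by the boundary map to $H^1(K,Z)$. So the Claim follows from the norm principle for groups of type $A$ \cite[Thm.~1.1]{BM}.

In the other types $S(G^{sc})\subset\{2,3\}$. Let $\beta\in\mathcal B(L)$, and let $X$ be the $G^{sc}$-torsor induced by $\cores(\beta)$. The restriction of $\cores(\beta)$ to $L$ is the sum of the conjugates of $\beta$, so $X(L)\ne\emptyset$. The set $X(L)/R$ is then principal homogeneous under $G^{sc}(L)/R$. A point of it gives a cocycle of $\Gamma$ with values in this group. By Lemma \ref{locfin} and Corollary \ref{killed}, the values lie in a finite $\Gamma$-stable subgroup of order prime to $|\Gamma|$. By the Schur--Zassenhaus theorem the cocycle is a coboundary. So $\Gamma$ has a fixed point in $X(L)/R$, and Theorem \ref{ThmA} gives $X(k)\neq\emptyset$. This proves the Claim.

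Let $H^0_{ab}(K,G)$ be the flat hypercohomology group $\mathbb H^0(K,Z\to Z(G))$, where $Z$ is placed in degree $-1$. There is a natural exact sequence
$$G(K)\to H^0_{ab}(K,G)\to H^1(K,G^{sc}),$$
whose second map is the composite through $H^1(K,Z)$; see \cite{Bo}, \cite{GA}. The map $\mu$ on $G(K)$ factors through a homomorphism $H^0_{ab}(K,G)\to C(K)$. This homomorphism and the map to $H^1(K,Z)$ are induced by morphisms of complexes, so they commute with corestriction.

Let $g\in G(L)$. By the Claim, the corestriction of its class in $H^0_{ab}(L,G)$ comes from an element $g_0\in G(k)$. Then $\mu(g_0)=N_{L/k}(\mu(g))$.
\end{proof}

\begin{proof}[The general case]
Let $K$ be the fraction field of $\mathcal O$, and let $g\in G(\mathcal O')$. The fibre of $\mu$ over $N_{\mathcal O'/\mathcal O}(\mu(g))$ is a torsor under the reductive group scheme $\ker\mu$. It has a $K$-point by the case of a field. By Theorem \ref{GS} it has an $\mathcal O$-point.
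\end{proof}

\end{document}
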